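# SHORT INTEGRAL MOMENTS OF AUTOMORPHIC L–FUNCTIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be any cuspidal representation of $GL_2$ over any number field. We prove an asymptotic formula for the second moment of $L(\frac12,\pi\otimes\chi)$ over Grössencharakteren whose archimedean parameters lie in a box. At conductor $T$, the error term saves a power whenever the box has volume at least $T^{2/3+\varepsilon}$. The same Poincaré series give the Weyl bound in all archimedean aspects. For characters of arbitrary conductor they give an exponent below the Burgess exponent $3/8$.

1. Introduction
2. Poincaré series
3. Unwinding along the split torus
4. Asymptotic formula
5. Twists of arbitrary conductor

Appendix 1: Local integrals

Appendix 2: A trilinear character sum

## §1. Introduction

Mean values of $L$–functions on the critical line go back to Hardy, Littlewood and Ingham. The shorter the average, the more it says about individual values. For a holomorphic cuspform $f$ on $SL_2(\mathbb Z)$, Good [G] proved

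$$\int_0^T|L(\tfrac12+it,f)|^2\,dt=T(c_1\log T+c_0)+O(T^{2/3+\varepsilon})\tag{1.1}$$

This evaluates the moment on intervals slightly longer than $T^{2/3}$, and it implies the Weyl bound.

Over a number field $k$ the natural average includes twists by Grössencharakteren, as Sarnak [S] observed for $\mathbb Q(i)$. For every $k$, Diaconu and Garrett [DG1] proved

$$\sum_\chi\int_{-\infty}^\infty|L(\tfrac12+it,\pi\otimes\chi)|^2M_{\chi,T}(t)\,dt\sim c\,T(\log T)^{r_1+r_2}\tag{1.2}$$

Their weights spread over all archimedean conductors up to $T$. In [DG2] they obtained a power saving and broke convexity in the $t$–aspect. Blomer, Jana and Nelson [BJN] have since found an exact spectral identity with general weights, assuming principal series local components.

We show that the moment can be evaluated in families as short as Good's, for all $k$ and $\pi$. Let $h$ be a smooth weight concentrated on a box of archimedean parameters of volume $V$, centered at conductor $T$. Theorem 4.2 states that

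$$\int|L(\tfrac12,\pi\otimes\chi)|^2h(\chi)\,d\chi=\text{main term}+O\Big(\frac{T^{1+\varepsilon}}{\sqrt V}\Big(1+\frac{V^3}{T^2}\Big)^{7/64}\Big)\tag{1.3}$$

The main term is explicit and of size $V\log T$. The error is smaller by a power once $V\ge T^{2/3+\varepsilon}$, whatever the shape of the box.

Theorem 5.1 treats individual values. Let $\chi$ have finite conductor $\mathfrak q$ and analytic conductor $T=\mathrm N\mathfrak q\cdot T_\infty$. Then

$$L(\tfrac12,\pi\otimes\chi)\ll T^{1/3+\varepsilon}\qquad\text{if }T_\infty\ge \mathrm N\mathfrak q^{1/2}\tag{1.4}$$

and the same holds for suitably factorable $\mathfrak q$. Beyond $\mathbb Q$, the closest result is that of Gao, Li and Qi [GLQ1], for unramified $\pi$ and $\chi$ over imaginary quadratic fields of class number one. For special moduli over $\mathbb Q$, see [BM], [MS], [GLQ2], [LM], and for self-dual twists see [CI].

One would like (1.4) for every $\chi$, and we do not achieve this. To our knowledge, the best general exponent has been $3/8$, even for prime moduli over $\mathbb Q$. It is due to Bykovskiĭ [By] and Blomer–Harcos [BH1] over $\mathbb Q$, and to Yang [Y] over number fields. We prove

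$$L(\tfrac12,\pi\otimes\chi)\ll T^{3/8-10^{-5}}\qquad\text{for every }\chi\tag{1.5}$$

In the prime conductor aspect the exponent is $3/8-1/2048+\varepsilon$.

As in [DG1], we pair a Poincaré series with a product of two cuspforms. Our data oscillate, and we estimate the norm of the series by counting matrices instead of decomposing it spectrally. Several ideas come from elsewhere. Prescribing weights in the Kirillov model and translating test vectors follow [BH2] and [MV]. The use of two widely separated translates of a bounded cuspform follows Bernstein–Reznikov [BR]. Our elongated data are related to the scaled norms of [FFT] and the enlarged spectral averages of [JM]. The amplification is that of [By], [BH1], [FKM] and [Y], where the off-diagonal terms are bounded in absolute value. For (1.5) we find cancellation among these terms by regarding them as a trilinear form in $ad$, $bc$ and $ad-bc$.

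Section 2 introduces the Poincaré series. Section 3 evaluates certain periods along the split torus, and Section 4 assembles them into (1.3). Section 5 proves (1.4) and (1.5). The two appendices contain the local integrals and the trilinear estimate.

## §2. Poincaré series

Let $k$ have integers $\mathfrak o$, adeles $\mathbb A$, ideles $\mathbb J$ and standard additive character $\psi$. Put $G=GL_2$ and

$$n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix}\qquad a_y=\begin{pmatrix}y&0\\0&1\end{pmatrix}\qquad w_\circ=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$$

Fix a cuspidal representation $\pi$ of $G_{\mathbb A}$ with unitary central character. Implied constants may depend on $k$, $\pi$ and $\varepsilon$. Let $S_0$ consist of the primes dividing $2$, the different, or the conductor of $\pi$. Let $\theta=7/64$ be the exponent toward Ramanujan from [BB].

At archimedean $\nu$, let $|\cdot|$ be the usual absolute value and $d_\nu=[k_\nu:\mathbb R]$. At finite $\nu$, let $|\cdot|$ be normalized and $d_\nu=1$. For an idele or a tuple of positive numbers, write $\|y\|=\prod|y_\nu|^{d_\nu}$.

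For a unitary character $\chi$ and archimedean $\nu$, define $\tau_\nu=\tau_\nu(\chi)\in k_\nu$ by

$$\chi_\nu(e^z)=\psi_\nu(-\tau_\nu z)$$

and put $t_\nu=1+|\tau_\nu|$. At finite $\nu$, let $t_\nu$ be the norm of the conductor of $\chi_\nu$. The analytic conductor is $T=\|t\|$, which we may assume large. We drop the index $\nu$ in local arguments.

A quantity is *negligible* if it is $O_j(T^{-j})$ for every $j$. A function on a fixed compact set is *flat* if its derivatives of each order are bounded independently of all parameters.

A compactly supported flat function, with scalar values or values in the smooth vectors of $\pi$ of fixed level, has a rapidly convergent Fourier series. Each estimate below uses finitely many derivatives. So we may replace such a function by a single vector times a product of flat functions, one for each place. We call this *separating variables*.

We use the following standard counts. A *box* of volume $\|y\|$ is a set $\{x\in\mathbb A:|x_\nu|\le|y_\nu|\text{ for all }\nu\}$.

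**(2.1)** A box contains $O(\|y\|)$ elements of $k^\times$, and any translate of it contains $O(1+\|y\|)$ elements of $k$. An element of $k^\times$ has $O(T^\varepsilon)$ factorizations $bc$ with $b,c\in k$ in given boxes of volume at most $T^{O(1)}$.

For $g_0\in G_{\mathbb A}$ and compactly supported $\varphi$, put

$$\text{Pé}(g)=\sum_{\gamma\in G_k}\varphi(g_0^{-1}\gamma g)\qquad R(\gamma)=\int_{G_{\mathbb A}}\varphi(\gamma g)\overline{\varphi(g)}\,dg\tag{2.2}$$

Write $\gamma^*=g_0^{-1}\gamma g_0$. For left $G_k$–invariant $\Psi$, unwinding gives

$$\int_{G_{\mathbb A}}\varphi(g)\Psi(g_0g)\,dg=\int_{G_k\backslash G_{\mathbb A}}\text{Pé}\cdot\Psi\qquad\quad\|\text{Pé}\|_2^2=\sum_{\gamma\in G_k}R(\gamma^*)\tag{2.3}$$

On the support of our data, $\|\det g\|$ varies by a bounded factor. Thus Pé is supported on a set of bounded volume.

We use two kinds of local data. At an archimedean place, data of the *first kind*, with parameter $E\ge1$, are

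$$\varphi_\nu\Big(n_u\begin{pmatrix}s&0\\z&s'\end{pmatrix}\Big)=E^{-d_\nu}\chi(u)\,A(u,s,s',z/E)\tag{2.4}$$

where $A$ is flat and supported in $|u|\asymp|s|\asymp|s'|\asymp1$, $z/E\ll1$.

At a finite place $\mathfrak p$, the parameter $E$ is a power of $\mathrm N\mathfrak p$. Let $B$ be the group of lower triangular matrices as above with $s,s'$ units and $|z|\le E$. For $\mathfrak p\in S_0$, require also $s,s'\equiv1\bmod\mathfrak p^e$ and $|z|\le E\,\mathrm N\mathfrak p^{-e}$, with $e$ fixed and large. Put $\varphi_\nu(n_ub)=\chi(u)/\operatorname{vol}B$ for units $u$ and $b\in B$, and extend by zero. Outside $S_0$ we use these data only for ramified $\chi_\nu$.

In the next two statements, $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G_\nu$ and $m=\max(|b|,|c|)$.

**Proposition 2.6.** *For data of the first kind write $R_\nu=E^{-d_\nu}J_\nu$. On the support of $J_\nu$,*

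$$|\det\gamma|\asymp1\qquad m\ll E\qquad a,d\ll1+m\asymp1+\min(|b|,|c|)$$

*We have $J_\nu\ll(1+m)^{-d_\nu}$. We also have*

$$J_\nu(\gamma)\ll(1+tm)^{-d_\nu/2}$$

*outside the* exceptional *case where $\nu=\mathfrak p\notin S_0$, $t=\mathrm N\mathfrak p$ and $a\equiv d\equiv0\bmod\mathfrak p$. If $\nu\notin S_0$ is finite and $bc=0$, then $J_\nu\ll(1+tm)^{-1}$.*

Data of the *second kind* occur at archimedean places with $t$ large. Let $1\le H\ll t$, $\delta=H/t$ and $w=u+\delta\eta$, and put

$$\varphi_\nu\Big(\begin{pmatrix}w&u\\1&1\end{pmatrix}\begin{pmatrix}s&0\\0&s'\end{pmatrix}\Big)=\delta^{d_\nu}\chi(u/w)\,A(u,\eta,s,s')\tag{2.7}$$

Here $A$ is flat and supported where $|u|\asymp|\eta|\asymp1$, $|\log(w/u)|\le2$ and $|\log s|,|\log s'|\le\frac14$. Haar measure is $|w-u|^{-2d_\nu}du\,dw\,d^\times s\,d^\times s'$, so these data have bounded $L^1$ norm.

**Proposition 2.8.** *For data of the second kind, $R_\nu$ is supported where $|\det\gamma|\asymp1$ and $a,d\ll1+m\ll t$. For every $j$,*

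$$R_\nu(\gamma)\ll_j\delta^{d_\nu}\big(1+H\min(1,m)\big)^{-j}$$

**Proof** of both propositions: See Appendix 1. ∎

## §3. Unwinding along the split torus

Let $\mathcal C$ be the group of unitary idele class characters unramified at all finite places. Its Haar measure is a sum over Grössencharakteren and an integral in $t$, as in (1.2). Other bounded ramification is covered by replacing $\pi$ with finitely many twists.

Let $f_1,f_2\in\pi$ have Whittaker functions $W_i\otimes W_{\rm fin}$, with $W_{\rm fin}$ the newvector. To $\Phi=f_1\bar f_2$ attach

$$h_\Phi(\chi)=\iint_{k_\infty^\times\times k_\infty^\times}W_1(a_{y_1})\overline{W_2(a_{y_2})}\,\chi(y_1/y_2)\,d^\times y_1\,d^\times y_2$$

With $W_{\rm fin}$ suitably scaled, Hecke's integral and the Plancherel theorem give

$$I(\Phi):=\int_{\mathbb J/k^\times}\Phi(a_y)\,d^\times y=\int_{\mathcal C}|L(\tfrac12,\pi\otimes\chi)|^2h_\Phi(\chi)\,d\chi\tag{3.1}$$

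The constant term $\Phi_{\rm ct}$ satisfies

$$\int_{\mathbb J/k^\times}\Phi_{\rm ct}(a_y)\|y\|^sd^\times y=D(s)\mathcal Z(s)\qquad\mathcal Z(s)=\int_{k_\infty^\times}W_1\overline{W_2}(a_y)\|y\|^sd^\times y\tag{3.2}$$

Up to finitely many local factors, $D(s)$ is $L(1+s,\pi\times\tilde\pi)/\zeta_k(2+2s)$. In $\Re s\ge-\frac12$ it has polynomial growth and only a simple pole at $0$. There $\mathcal Z$ is holomorphic and rapidly decreasing on vertical lines.

Let $\tilde D,\tilde{\mathcal Z}$ correspond in the same way to $\tilde\Phi(g)=\Phi(gw_\circ)$, and set

$$\mathcal M(\Phi)=\operatorname*{Res}_{s=0}\ \frac{D(s)\mathcal Z(s)+\tilde D(s)\tilde{\mathcal Z}(s)}s$$

Both $I$ and $\mathcal M$ are continuous sesquilinear forms in $W_1,W_2$. We extend all this notation to integrals of products.

**Lemma 3.3.** *There are real constants $c_1>0$ and $c_0$, depending only on $\pi$ and the Haar measures, such that*

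$$\mathcal M(\Phi)=\int_{\widehat{k_\infty^\times}}h_\Phi(\chi)\Big(c_1\Re\frac{L_\infty'}{L_\infty}(\tfrac12,\pi_\infty\otimes\chi)+c_0\Big)d\chi$$

**Proof:** The Kirillov inner product is invariant. Hence $D$ and $\tilde D$ have the same positive residue, and $\mathcal Z(0)=\tilde{\mathcal Z}(0)=\int h_\Phi$.

Let $\zeta_i(\chi)=\int W_i(a_y)\chi(y)d^\times y$. For imaginary $s$, Plancherel and the local functional equation give

$$\mathcal Z(s)=\int\zeta_1(\chi\|\cdot\|^s)\overline{\zeta_2(\chi)}\,d\chi\qquad\tilde{\mathcal Z}(s)=\int\frac{\gamma(\frac12-s,\pi_\infty\otimes\chi)}{\gamma(\frac12,\pi_\infty\otimes\chi)}\,\zeta_1(\chi\|\cdot\|^{-s})\overline{\zeta_2(\chi)}\,d\chi$$

Since $-\gamma'/\gamma=2\Re\,L'_\infty/L_\infty$ at $\frac12$, we get $\mathcal Z'(0)+\tilde{\mathcal Z}'(0)=2\int h_\Phi\,\Re(L_\infty'/L_\infty)$. The lemma follows. ∎

In particular, $I$ and $\mathcal M$ are unchanged when $\Phi$ is right translated by $a_y$ with $y\in k_\infty^\times$.

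Now fix a unitary character $\chi_0$ of $k_\infty^\times$, with parameters $t_\nu$ and $T$, and let $Z=T^\varepsilon$. Split the archimedean places into two sets, with the following data.

- For $\nu\in S_1$: $\ X_\nu=t_\nu$, $\ Z\le H_\nu\ll t_\nu$, $\ \delta_\nu=H_\nu/t_\nu$, and $w_\nu=u_\nu+\delta_\nu\eta_\nu$.
- For $\nu\in S_2$: $\ 1\le X_\nu\ll Zt_\nu$, $\ H_\nu=1$, and $w_\nu=u_\nu$.

A *packet* is a function

$$\Phi(g)=\int A(u,\eta)\,\chi_0(u/w)\,f_1(g\,n_ua_{1/X})\,\overline{f_2(g\,n_wa_{1/X})}\;du\,d\eta\tag{3.4}$$

Here $A$ is flat and supported where $|u_\nu|\asymp|\eta_\nu|\asymp1$ and $|\log(w_\nu/u_\nu)|\le\frac32$. The vectors $f_i$ are translates of one fixed vector by elements of $G_\infty$ depending flatly on $(u,\eta)$. At places of $S_2$ only, we allow derivatives of order $j$ to be as large as $Z^{O(j+1)}$.

**Proposition 3.5.** *For a packet,*

$$I(\Phi)=\mathcal M(\Phi)+O\Big(Z^{O(1)}\Big(\frac{\|H\|}{\|X\|}\Big)^{1/2}\Big(1+\frac{\|X\|}{\|H\|^3}\Big)^\theta\Big)$$

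**Proof:** The identity

$$w_\circ n_ua_{1/X}=n_{-1/u}\,a_{1/X}\begin{pmatrix}1/u&0\\1/X&u\end{pmatrix}$$

shows that $\tilde\Phi$ is again a packet, with $\bar\chi_0$ and a translate of $W_{\rm fin}$. Also $\Phi(a_y)=\tilde\Phi(a_{1/y})$. It therefore suffices to show that the integral of $\Phi(a_y)$ over $\|y\|\ge1$ is the residue of $D\mathcal Z/s$, up to the stated error.

*The constant term.* Its integral over $\|y\|\ge1$ is $\frac1{2\pi i}\int_{(1)}D(s)\mathcal Z(s)\,ds/s$. Move to $\Re s=-\frac12$, collecting the residue. If $S_1$ is empty, the remaining integral is $O(Z^{O(1)}\|X\|^{-1/2})$.

Suppose that $S_1$ contains a place $\nu$. For fixed $\eta$, the constant term of the product in (3.4) depends on $u$ only through the flat vectors $f_i$. The phase of $\chi_0(u/w)$ has $u_\nu$–derivative of size $H_\nu\ge Z$, and higher derivatives $O(H_\nu)$. Integration by parts shows that $\Phi_{\rm ct}$ and the remaining Mellin integral are negligible. For the same reason, so is the projection $\Phi^1$ of $\Phi$ to the one-dimensional representations.

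*Large $y$.* Right translation by $n_x$ amounts to shifting $u$ in (3.4). So each derivative in $x_\nu$ costs $Z^{O(1)}H_\nu$. The Fourier coefficient of $\Phi$ at $a_y$ indexed by $\xi\in k^\times$ thus decays rapidly once some $|\xi y_\nu|$ exceeds $Z^{O(1)}H_\nu$. It vanishes unless the finite part of $\xi y$ is in a fixed compact set. By the product formula, $\Phi-\Phi_{\rm ct}$ contributes negligibly outside the range

$$1\le\|y\|\le Z^{O(1)}\|H\|\tag{3.6}$$

*The range (3.6).* Put $\Phi^0=\Phi-\Phi^1$, so that $\Phi-\Phi_{\rm ct}=\Phi^0-\Phi^0_{\rm ct}$. It is enough to bound $\Phi^0(g_0)$ by the stated error. Here $g_0=a_y$ if $S_1\ne\emptyset$, and $g_0=n_xa_y$ with arbitrary $x\in\mathbb A$ if $S_1=\emptyset$.

Let $X_2$ be the restriction of $X$ to $S_2$. Choose $1\le E_\nu\le X_\nu$ on $S_2$ with

$$\|E\|=\min(\|X_2\|,\|H\|^2)$$

At $\nu\in S_2$, for $g$ in the coordinates of (2.4),

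$$g\,a_{1/X}=n_ua_{1/X}\begin{pmatrix}s&0\\z/X&s'\end{pmatrix}$$

Let $\iota$ be $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on $S_1$ and the identity elsewhere. At $\nu\in S_1$, for $g$ in the coordinates of (2.7),

$$g\,a_{1/H}=n_ua_{1/X}\begin{pmatrix}\eta s&0\\s/H&s'\end{pmatrix}\qquad g\,\iota\,a_{1/H}=n_wa_{1/X}\begin{pmatrix}-\eta s'&0\\s'/H&s\end{pmatrix}$$

All three triangular factors are flat. Absorb their inverses into $f_1,f_2$, average over $s,s',z/E$ with a bump function, and separate variables. Then $\Phi(g_0)$ becomes a rapidly convergent sum of terms

$$\int\varphi(g)\,\Psi(g_0g\,a_{1/X_2})\,dg\qquad\quad\Psi(g)=f_1(g\,a_{1/H})\,\overline{f_2(g\,\iota\,a_{1/H})}$$

The data $\varphi$ are of the second kind on $S_1$, and of the first kind with trivial character on $S_2$. Their finite part is the normalized characteristic function of a fixed compact open subgroup. The same formula holds with $\Phi^0$ and $\Psi^0$. From here on we use boundedly many derivatives on $S_2$, at a cost of $Z^{O(1)}$. Since cuspforms are bounded, $\Psi$ and these derivatives are $O(Z^{O(1)})$.

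We claim that

$$\|\text{Pé}\|_2^2\ll Z^{O(1)}\|\delta\|/\|E\|\qquad\text{where }\|\delta\|=\|H\|\,\|X_2\|/\|X\|\tag{3.7}$$

If $S_1$ is empty, then $E=1$ and $R$ has fixed compact support. By (3.6) only $Z^{O(1)}$ terms occur in (2.3), which proves the claim.

Otherwise, let $\gamma$ have entries $a,b,c,d$, so that $\gamma^*$ has entries $a,b/y,cy,d$. The determinant takes $O(1)$ values. By Proposition 2.8, up to a negligible error we may assume $m_\nu(\gamma^*)\le Z^{1/2}/H_\nu$ on $S_1$. In particular $ad\neq0$.

Fix dyadically the sizes of $1+m_\nu$ on $S_2$, and put $Y=\prod_{S_2}(1+m_\nu)^{d_\nu}\ll\|E\|$. Each term of (2.3) is $O(\|\delta\|/(\|E\|Y))$. The entries $b,c$ lie in boxes of volumes $Z^{O(1)}Y\|y\|^{\pm1}/\|H\|$. Given $b$ and $c$, there are $O(Z)$ choices of $a,d$. By (2.1), the number of terms is at most

$$Z^{O(1)}\Big(1+\frac{Y\|y\|}{\|H\|}+\frac{Y^2}{\|H\|^2}\Big)\ll Z^{O(1)}Y$$

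This proves (3.7).

Right derivatives on $S_2$ of $g\mapsto\varphi(ga_E)$ have the same form, with another flat amplitude. So (3.7) also bounds the Sobolev norms on $S_2$ of $\text{Pé}(ga_E)$, and of its integral over the center.

We now use decay of matrix coefficients ([MV], §2.5, with [BB]). On the complement of the one-dimensional representations in $L^2(PGL_2(k)\backslash PGL_2(\mathbb A))$, a matrix coefficient at $a_{E/X_2}$ is $O((\|X_2\|/\|E\|)^{\theta-1/2+\varepsilon})$ times Sobolev norms of bounded order on $S_2$. Hence

$$\Phi^0(g_0)\ll Z^{O(1)}\Big(\frac{\|\delta\|}{\|E\|}\Big)^{1/2}\Big(\frac{\|X_2\|}{\|E\|}\Big)^{\theta-1/2}=Z^{O(1)}\Big(\frac{\|H\|}{\|X\|}\Big)^{1/2}\Big(\frac{\|X_2\|}{\|E\|}\Big)^\theta$$

Since $\|X_2\|\ll\|X\|/\|H\|$, the proposition follows. ∎

## §4. Asymptotic formula

At each archimedean place fix a Schwartz function $g_\nu(x)=\int\hat g_\nu(z)\psi_\nu(-xz)\,dz$, with $\hat g_\nu$ supported in $|z|\le1$. Let $\chi_0$, $t_\nu$, $T$ be as above. For $1\le\Delta_\nu\le t_\nu$ put

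$$h(\chi)=\prod_{\nu\mid\infty}g_\nu\Big(\frac{\tau_\nu(\chi)-\tau_\nu(\chi_0)}{\Delta_\nu}\Big)\qquad V=\|\Delta\|\tag{4.1}$$

**Theorem 4.2.** *For every number field $k$ and every cuspidal $\pi$ with unitary central character, uniformly in $\chi_0$ and $\Delta$,*

$$\int_{\mathcal C}|L(\tfrac12,\pi\otimes\chi)|^2h(\chi)\,d\chi=\int_{\widehat{k_\infty^\times}}h(\chi)\Big(c_1\Re\frac{L_\infty'}{L_\infty}(\tfrac12,\pi_\infty\otimes\chi)+c_0\Big)d\chi+O\Big(\frac{T^{1+\varepsilon}}{\sqrt V}\Big(1+\frac{V^3}{T^2}\Big)^\theta\Big)$$

*with $c_1,c_0$ as in Lemma 3.3.*

**Proof:** We construct $\Phi$ with $h_\Phi=h$ and cut it into packets, one place at a time. Locally,

$$h(\chi)=\int\kappa(r)\chi(r)\,d^\times r\qquad\kappa(r)=\Delta^{d_\nu}\hat g(\Delta\log r)\,\chi_0(r)^{-1}$$

Fix $U\in C_c^\infty(k_\nu^\times)$ with $\int U\,d^\times y=1$. Fix a vector $W_0\in C_c^\infty(k_\nu^\times)$ in the Kirillov model, equal to $1$ on a large compact set. Fourier inversion gives

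$$\kappa(y_1/y_2)U(y_2)=\iint\mathcal K(x_1,x_2)\,\psi(x_1y_1)W_0(y_1)\,\overline{\psi(x_2y_2)W_0(y_2)}\,dx_1dx_2$$

where

$$\mathcal K(x_1,x_2)=\int\kappa(r)\,U^*(x_1r-x_2)\,dr\qquad U^*(x)=\int U(y)|y|^{d_\nu}\psi(-xy)\,dy\tag{4.3}$$

Take the product over archimedean places, and let $f_0$ correspond to $W_0\otimes W_{\rm fin}$. Then $h_\Phi=h$ for

$$\Phi(g)=\iint\mathcal K(x_1,x_2)\,f_0(gn_{x_1})\overline{f_0(gn_{x_2})}\,dx_1dx_2$$

By continuity of $I$ and $\mathcal M$, we may discard any part of a local kernel that is $O_j((T+|x_1|+|x_2|)^{-j})$ for all $j$.

Decompose smoothly $\kappa=\kappa_0+\sum_H\kappa_H$. Here $\kappa_0$ is supported in $|r-1|\le2Z/t$, and $\kappa_H$ in $|r-1|\asymp H/t$, for dyadic $Z\le H\ll t/\Delta$.

*The piece $\kappa_H$.* After opening $U^*$, the phase in (4.3) has $r$–derivative $\tau(\chi_0)/r-x_1y$. The amplitude varies on the scale $H/t$. Integration by parts lets us discard everything outside $|x_1|\asymp t$. By the decay of $U^*$, we may then restrict smoothly to $|x_2-x_1|\asymp H$ and $|\log(x_2/x_1)|\le\frac32$. Substituting $r=(x_2+\xi)/x_1$, the kernel becomes

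$$\frac{\chi_0(x_1/x_2)}{|x_1|^{d_\nu}}\int\chi_0\Big(1+\frac\xi{x_2}\Big)^{-1}(\kappa_H\chi_0)\Big(\frac{x_2+\xi}{x_1}\Big)\,U^*(\xi)\,d\xi$$

Put $x_1=tu$ and $x_2=x_1+H\eta$. A derivative of the integrand in $u$ or $\eta$ costs $O(1+|\xi|)$. So the kernel is $(\Delta/t)^{d_\nu}\chi_0(u/w)$ times a flat function. Including the Jacobian, we obtain a place of $S_1$ with coefficient $(\Delta XH/t)^{d_\nu}$.

*The piece $\kappa_0$.* Its $j$th derivatives are $O(\Delta^{d_\nu}t^j)$. As before, we may restrict to $|x_1|\ll Zt$ and $|x_2-x_1|\le Z^3$. Fix $x_2-x_1$ and absorb $n_{x_2-x_1}$ into $f_2$. By (4.3), the $j$th derivatives of the kernel in $x_1$ are then $O((\Delta Z/t)^{d_\nu}(Z/t)^j)$.

Cut dyadically and write $x_1=Xu$ with $|u|\asymp1$. On the part $|x_1|\le2$, take $X=1$ and $u=x_1+3$, and absorb $n_{-3}$ into both vectors. We obtain a place of $S_2$ with coefficient $Z^{O(1)}(\Delta XH/t)^{d_\nu}$.

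Thus $\Phi$ is a combination of packets, right translated by $a_X$, with coefficients $Z^{O(1)}V\|X\|\|H\|/T$. Moreover $\|X\|\ll Z^{O(1)}T$ and $\|H\|\ll T/V$. By Proposition 3.5,

$$I(\Phi)-\mathcal M(\Phi)\ll Z^{O(1)}\max_H\ \frac{V\|H\|^{3/2}}{\sqrt T}\Big(1+\frac T{\|H\|^3}\Big)^\theta$$

The last expression increases with $\|H\|$, and $\|H\|=T/V$ gives the stated error. Now apply (3.1) and Lemma 3.3. ∎

**Corollary 4.4.** *Let $\mathcal F=\{\chi\in\mathcal C:|\tau_\nu(\chi)-\tau_\nu(\chi_0)|\le\Delta_\nu\text{ for all }\nu\mid\infty\}$. Then*

$$\int_{\mathcal F}|L(\tfrac12,\pi\otimes\chi)|^2d\chi\ll T^\varepsilon\big(V+T/\sqrt V\big)$$

*If $\min\Delta_\nu\to\infty$ and $V\ge T^{2/3+\varepsilon}$, the integral is asymptotic to $c\,V\log T$, with $c=c(\pi)>0$.*

**Proof:** By Stirling's formula, $\Re(L'_\infty/L_\infty)=\sum d_\nu\log(1+|\tau_\nu(\chi)|)+O(1)$. So the main term of Theorem 4.2 is $c_1\log T\int h+O(V)$. For the upper bound, take $g_\nu$ majorizing the characteristic function of the unit ball.

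For the asymptotic, squeeze that characteristic function between Schwartz functions $g_\nu^\pm$ that are close in $L^1$ and have compactly supported Fourier transforms. These are allowed in (4.1) after dividing $\Delta_\nu$ by a constant. The product of the characteristic functions lies between $\prod g^+_\nu$ and $\prod g_\nu^+-\sum_\nu(g_\nu^+-g_\nu^-)\prod_{\nu'\ne\nu}g_{\nu'}^+$. Apply the theorem to each product. ∎

## §5. Twists of arbitrary conductor

Let $\chi$ be any unitary idele class character, with conductor $\mathfrak q$ and $T=\mathrm N\mathfrak q\cdot T_\infty$. A *divisor* of $T$ is a number $\|E\|$, where $1\le E_\nu\le t_\nu$ everywhere and $E_{\mathfrak p}$ is a power of $\mathrm N\mathfrak p$. Equivalently, it is the norm of a divisor of $\mathfrak q$ times a real number in $[1,T_\infty]$.

**Theorem 5.1.** (a) *For every divisor $\|E\|$ of $T$,*

$$L(\tfrac12,\pi\otimes\chi)\ll T^\varepsilon\big(T^{1/4}\|E\|^{1/4}+T^{3/8}\|E\|^{-1/8}\big)$$

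(b) *For every $\chi$ we have $L(\frac12,\pi\otimes\chi)\ll T^{3/8-10^{-5}}$. If $\mathfrak q$ is prime, then*

$$L(\tfrac12,\pi\otimes\chi)\ll T_\infty^3\,\mathrm N\mathfrak q^{3/8-1/2048+\varepsilon}$$

Taking $\|E\|=T^{1/3}$ gives (1.4), and also the Weyl bound when $\mathfrak q$ is a cube. If all primes dividing $\mathfrak q$ have norm at most $P$, there is a divisor in $[T^{1/3}P^{-2/3},T^{1/3}P^{1/3}]$, and (a) gives $T^{1/3+\varepsilon}P^{1/12}$.

**Proof of (a):** *Reduction to a Poincaré series.* Let $S$ consist of $S_0$, the archimedean places and the primes dividing $\mathfrak q$. Apply the approximate functional equation [H], and factor out the absolutely convergent contribution of $S_0$. Split into dyadic ranges and ideal classes, and choose a smooth fundamental domain for the units. After separating variables, it suffices to bound

$$\mathcal S=\sum_{\xi\in k^\times}W^S(a_{\xi y})\prod_{\nu\in S}(\chi_\nu^{-1}U_\nu)(\xi y_\nu)\qquad\|y\|^{-1}=N\le T^{1+\varepsilon}$$

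Here $W^S$ is the spherical Whittaker function outside $S$. The function $U_\nu$ is the characteristic function of the units for finite $\nu$, and is flat with compact support in $k_\nu^\times$ otherwise. Rankin–Selberg theory gives $|\mathcal S|^2\ll T^\varepsilon N$.

For $\nu\in S$ choose $x_\nu$ with $|x_\nu|\asymp t_\nu$, and a function $A_\nu$, such that

$$\mathcal G_\nu=\int\chi_\nu(u)\psi(x_\nu u)A_\nu(u)\,du\quad\text{ has size }\gg t_\nu^{-d_\nu/2}$$

At finite places take $A_\nu=U_\nu$, so that $\mathcal G_\nu$ is a Gauss sum. At archimedean places take a bump function near $1$. For large $\tau_\nu$ put $x_\nu=\tau_\nu$ and use stationary phase. For bounded $\tau_\nu$ put $x_\nu=1$ and use a narrow bump.

In the Kirillov model we then have the exact identity

$$\chi_\nu^{-1}U_\nu=\mathcal G_\nu^{-1}\int\chi_\nu(u)\,\pi(n_{x_\nu u})W_u\,du\qquad W_u(y)=U_\nu(y)|y|^{d_\nu}A_\nu(uy)$$

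At finite places, $W_u=U_\nu$ for every unit $u$. At finite $\nu\notin S_0$ it may be replaced by the spherical vector, since the Gauss sum vanishes when $y$ is not a unit. Consequently

$$\mathcal S=O(T^{1/2})\int\chi_S(u)\,f_u(g_0n_ua_{1/x})\,du\qquad g_0=a_{y_0},\quad y_0=xy,\quad\|y_0\|\asymp T/N$$

where $f_u\in\pi$ is flat and has fixed level.

Conjugation by $a_x$ replaces the entry $z$ in (2.4) by $z/x$. Since $E_\nu\le t_\nu$, the resulting triangular matrices are flat at infinity and fix $f_u$ at finite places. Average over them and separate variables, as in Section 3. This produces data of the first kind on $S$, integrated against the bounded function $\Psi(g)=f(ga_{1/x})$.

*Amplification.* Let $T^\varepsilon\le L\le T$, and let $\lambda$ denote the Hecke eigenvalues of $\pi$. Over primes of norm in $[L,2L]$ we have

$$\sum|\lambda(\mathfrak l)|^2\log\mathrm N\mathfrak l\sim L\qquad\sum|\lambda(\mathfrak l)|^4\ll L^{1+\varepsilon}$$

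by the Rankin–Selberg prime number theorem and the Gelbart–Jacquet lift. So there is a set $\mathcal L$ of $\gg L^{1-\varepsilon}$ such primes, outside $S$ and in a single ideal class, with $|\lambda(\mathfrak l)|\ge\frac12$.

Put $\mu_{\mathfrak l}=\lambda(\mathfrak l)^{-1}\mathrm N\mathfrak l^{-1/2}$. Outside $S$, let $\varphi$ be the average over $\mathcal L$ of $\mu_{\mathfrak l}$ times the characteristic function of the $\mathfrak l$th Hecke double coset. This acts as the identity on $f$.

Let $\Gamma(\mathfrak l,\mathfrak l')$ consist of those $\gamma\in G_k$ such that, outside $S$, the entries of $\gamma^*$ lie in $\mathfrak l'^{-1}$ and $\det\gamma$ generates $\mathfrak l/\mathfrak l'$. Write $J(\gamma)=\prod_SJ_\nu(\gamma^*)$. By (2.3), Cauchy–Schwarz and the Hecke relations, it remains to estimate the right side of

$$|\mathcal S|^2\ll\frac{T^{1+\varepsilon}}{\|E\|}\bigg(\frac1{|\mathcal L|^2}\Big|\sum_{\mathfrak l,\mathfrak l'}\mu_{\mathfrak l}\bar\mu_{\mathfrak l'}\sum_{\Gamma(\mathfrak l,\mathfrak l')}J(\gamma)\Big|+\frac1L\sum_{\Gamma(\mathfrak o,\mathfrak o)}|J(\gamma)|\bigg)\tag{5.2}$$

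*Counting.* Fix $\mathfrak l,\mathfrak l'$ and one of the $O(1)$ possible determinants. For $\nu\in S$, fix within a factor $2$ the size $m_\nu$ of $\max(|b/y_0|,|cy_0|,1/t_\nu)$. Fix also the product $\mathfrak f$ of the exceptional primes. There are $O(T^\varepsilon)$ such choices. Put

$$X=\prod\max(1,m_\nu)^{d_\nu}\ll\|E\|\qquad Y=\prod\min(1,m_\nu)^{d_\nu}\qquad F=\mathrm N\mathfrak f$$

Proposition 2.6 gives $J\ll T^\varepsilon\min\big(1,(F/TXY)^{1/2}\big)$. By (2.1), up to a factor $T^\varepsilon$ the matrices are counted as follows.

1. Suppose $abcd\neq0$. Since $bc\equiv-\det\gamma\bmod\mathfrak f^2$, the product $bc$ lies in a translate of a box of volume $O((LXY/F)^2)$. It determines $ad$. The count is $1+(LXY/F)^2$.
2. Suppose $ad=0$. Then $bc=-\det\gamma$ and $Y\gg1$. The count is $1+LX/F$.
3. Suppose $bc=0$. Then $X\ll1$, $F=1$ and $ad=\det\gamma$. The count is $1+LYT/N$.

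Hence

$$\sum_{\Gamma(\mathfrak l,\mathfrak l')}|J|\ll T^\varepsilon\big(1+L^2\|E\|^{3/2}T^{-1/2}+LT^{1/2}/N\big)$$

and the same holds for $\Gamma(\mathfrak o,\mathfrak o)$ with $L=1$. Thus

$$|\mathcal S|^2\ll T^\varepsilon\Big(\frac T{\|E\|L}+L(T\|E\|)^{1/2}+\frac{T^{3/2}}{\|E\|N}\Big)$$

By the trivial bound we may assume $N\ge T^{3/4}\|E\|^{-1/4}$. The choice $L=\max(T^\varepsilon,T^{1/4}\|E\|^{-3/4})$ proves (a). ∎

For (b) we need cancellation in the first case of the count. Let $\mathfrak q_0$ be a prime, the square of a prime, or a product of two distinct primes. Put $Q=\mathrm N\mathfrak q_0$, and suppose each prime factor has norm at least $Q^{1/3}$. For a primitive character $\chi$ of $(\mathfrak o/\mathfrak q_0)^\times$, extended by zero, define

$$K(m,n)=Q^{-1/2}\sum_{x\in(\mathfrak o/\mathfrak q_0)^\times}\chi(1+x)\,\bar\chi\Big(1+\frac n{mx}\Big)$$

when $mn(m-n)$ is prime to $\mathfrak q_0$, and put $K(m,n)=0$ otherwise. Let $\mathcal B(M)$ be the set of integers of $k$ with all conjugates of absolute value at most $M^{1/[k:\mathbb Q]}$.

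**Proposition 5.3.** *For $Q^{1/2}\le M\le Q^{2/3}$ and arbitrary $|\alpha_i|\le1$,*

$$\sum_{m,n\in\mathcal B(M)}\alpha_1(m)\,\alpha_2(n)\,\alpha_3(m-n)\,K(m,n)\ll M^2Q^{-1/512+\varepsilon}$$

**Proof:** See Appendix 2. ∎

**Proof of (b):** Suppose first that $\mathfrak q=\mathfrak q_0\mathfrak q_1$, with $\mathfrak q_0$ as above and prime to $\mathfrak q_1$. Write $T=QT_1$. We show

$$L(\tfrac12,\pi\otimes\chi)\ll T_1^3\,Q^{3/8-1/2048+\varepsilon}\tag{5.4}$$

By convexity we may assume that $T_1\le Q$ and that $Q$ is large. By the trivial bound we may assume $N\ge T^{1/2}$. In (5.2) take all $E_\nu=1$ and $L=Q^{1/4+1/1024}$. Then $X\ll1$, and $\gamma^*$ is integral at the finite places of $S$. Call $\gamma$ *generic* if all entries of $\gamma^*$ are units at $\mathfrak q_0$.

The non-generic matrices contribute $O(T^\varepsilon)$ to $\sum_{\Gamma(\mathfrak l,\mathfrak l')}|J|$. In case 3 of the count, the last assertion of Proposition 2.6 gives $J\ll T^\varepsilon/(QY)$. The contribution is $O(T^\varepsilon(1+LT^{1/2}/Q))$, which is $O(T^\varepsilon)$ if $T_1\le Q^{1/4}$. We may assume this too, again by convexity. Case 2 contributes $O(T^\varepsilon(1+LT^{-1/2}))$.

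In case 1, let $\mathfrak p\mid\mathfrak q_0$ divide an entry. Either $Y/F\ll1/\mathrm N\mathfrak p$, or the congruence $bc\equiv0$ or $-\det\gamma\pmod{\mathfrak p}$ shrinks the box for $bc$ by a factor $\mathrm N\mathfrak p$. Either way the contribution is $O(T^\varepsilon(1+L^2T^{-1/2}/\mathrm N\mathfrak p))=O(T^\varepsilon)$.

The same counts show that the whole sum over $\Gamma(\mathfrak o,\mathfrak o)$ is $O(T^\varepsilon)$. All these terms together contribute $O(T^{1+\varepsilon}/L)$ to (5.2).

For generic $\gamma$, substituting $x=b/(y_0au)$ in formula (A1.1) below gives

$$\prod_{\nu\mid\mathfrak q_0}J_\nu(\gamma^*)=Q^{-1/2}\chi_{\mathfrak q_0}(a/d)\,K(ad,bc)$$

Choose an integral ideal $\mathfrak c$ prime to $S$, of norm $O(T^\varepsilon)$, in the class inverse to that of $\mathcal L$. Choose generators $\xi_{\mathfrak l'}$ of $\mathfrak c\mathfrak l'$ whose conjugates have comparable sizes, and replace $\gamma$ by $\xi_{\mathfrak l'}\gamma$. The displayed expression is unchanged. Now $\gamma^*$ has entries in $\mathfrak c$ at all finite places, $ad-bc$ generates $\mathfrak c^2\mathfrak l\mathfrak l'$, and $ad,bc\in\mathcal B(M)$ with $M\asymp(L\,\mathrm N\mathfrak c)^2$.

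The other factors $J_\nu(\gamma^*/\xi_{\mathfrak l'})$ are functions of the five variables $a,\,b/y_0,\,cy_0,\,d,\,\xi_{\mathfrak l'}$. At finite places they depend only on residues modulo $\mathfrak q_1$ times a fixed ideal, and we fix these residues. At infinity, after rescaling, they have fixed compact support and $j$th derivatives $O(t_\nu^j)$, and we apply Fourier inversion. This separates the five variables at total cost $O(T^\varepsilon T_1^5)$.

Group the terms by $m=ad$ and $n=bc$. The divisor bound controls the coefficients of $m$ and $n$, and $m-n$ determines at most two pairs $(\mathfrak l,\mathfrak l')$. Proposition 5.3 therefore yields

$$|\mathcal S|^2\ll T^{1+\varepsilon}\big(L^{-1}+T_1^5\,L^{-3}Q^{-1/2}\cdot L^4Q^{-1/512}\big)\ll T_1^6\,Q^{3/4-1/1024+\varepsilon}$$

This proves (5.4), and with it the assertion for prime $\mathfrak q$.

For general $\chi$, put $\eta=10^{-4}$. If $T$ has a divisor in $[T^\eta,T^{1/2-\eta}]$, then (a) gives the exponent $3/8-\eta/8+\varepsilon$, which suffices.

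Suppose there is no such divisor. Then $T_\infty<T^\eta$, and each prime dividing $\mathfrak q$ has norm below $T^\eta$ or above $T^{1/2-\eta}$. Multiply $T_\infty$ by the norms of the small prime factors, one at a time and with multiplicity. The product cannot jump over the interval, so its final value $T_1$ is below $T^\eta$. The remaining ideal $\mathfrak q_0$ has one or two prime factors, counted with multiplicity. Now (5.4) gives the exponent $3/8-1/2048+3\eta+\varepsilon$, which also suffices. ∎

**Concluding remarks.** Over $\mathbb Q$, the threshold $T^{2/3}$ in Theorem 4.2 is Good's, and we do not lower it. The Weyl bound for all characters, in particular for prime conductor, is not proved here. The numerical savings in Theorem 5.1(b) have not been optimized.

## Appendix 1. Local integrals

Write $\alpha(u)=au+b$, $\beta(u)=cu+d$ and $\gamma u=\alpha/\beta$. The logarithmic derivative of $\gamma u/u$ is

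$$F'(u)=-\frac{q(u)}{u\alpha\beta}\qquad q=\alpha\beta-u\det\gamma=cu\alpha+b\beta\qquad q'=2c\alpha$$

In all the integrals below, $|u|\asymp|\alpha|\asymp|\beta|\asymp|\det\gamma|\asymp1$. So $q\ll1$, which gives $1+|b|\asymp1+|c|$, and also $a,d\ll1+m$. Put $\rho=1/\max(1,m)$ and $\mu=m\rho=\min(1,m)$. Then $u$ is confined to a set of diameter $O(\rho)$, and $q^{(j)}\ll\mu\rho^{-j}$. At archimedean places it follows that $F^{(j+1)}\ll\mu\rho^{-j}$.

For data of the first kind we use

$$\gamma n_u=n_{\gamma u}\begin{pmatrix}\det\gamma/\beta&0\\c&\beta\end{pmatrix}$$

This gives $c\ll E$, and hence all the support conditions of Proposition 2.6, as well as $J_\nu\ll\rho^{d_\nu}$.

*First kind, archimedean places.* Here $J_\nu$ is the integral of $\chi(\gamma u/u)$ against an amplitude varying on the scale $\rho$. If $|c|/m$ is small, then $|q|\gg m$. Otherwise $\rho|q'|\gg\mu$. Thus $|F'|+\rho|F''|\gg\mu$. At a complex place the Hessian determinant of the phase has size $|\tau F''|^2$. Stationary phase gives

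$$J_\nu\ll\rho^{d_\nu}(1+tm\rho^2)^{-d_\nu/2}\le(1+tm)^{-d_\nu/2}$$

*First kind, finite places.* Let $\nu\notin S_0$ and $p=\mathrm N\mathfrak p$, and give $\mathfrak o_\nu$ measure $1$. Then

$$J_\nu(\gamma)=\int_\Omega\chi(\gamma u/u)\,du\qquad\Omega=\{|u|=|\alpha|=|\beta|=1\}\tag{A1.1}$$

provided $|\det\gamma|=1$ and $|c|\le E$. This normalization of Haar measure differs from the usual one by a factor $1+O(1/p)$, which costs $T^\varepsilon$ globally.

Put $\Lambda=tm\rho^2$. We need $J_\nu\ll\rho\Lambda^{-1/2}$, which is trivial for $\Lambda\le1$.

Suppose $\Lambda=p$. For $m<1$ and $m>1$ respectively,

$$\frac{\gamma u}u=\frac ad\Big(1+\frac b{au}-\frac{cu}d+O(t^{-1})\Big)\qquad\frac{\gamma u}u=-\frac ad\Big(1+\frac\beta d-\frac{\det\gamma}{a\beta}+O(t^{-1})\Big)$$

where the errors have absolute value at most $1/t$. The integral is $\rho/p$ times a Kloosterman or Ramanujan sum in $u$ or $\beta$, and Weil's bound applies. If $m=1$, then $t=p$ and we have a multiplicative character sum. The divisor of $\gamma u/u$ modulo $\mathfrak p$ is $[\gamma^{-1}0]+[\infty]-[\gamma^{-1}\infty]-[0]$. It has a simple zero or pole, so that Weil's bound applies, unless $\gamma$ is diagonal or antidiagonal modulo $\mathfrak p$. The former contradicts $m=1$, and the latter is the exceptional case.

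Suppose $\Lambda=p^{2j}$ or $p^{2j+1}$ with $j\ge1$. Put $r=\rho p^{-j}$ and $r'=\rho p^j/\Lambda$. For $u\in\Omega$ and $|z|<\rho$ we have $u+z\in\Omega$, and replacing $u$ by $u+z$ multiplies $\gamma u/u$ by

$$1+\frac{F'(u)z-cz^2/(u\beta)}{(1+z/u)(1+cz/\beta)}$$

On $|z|\le r'$, the value of $\chi$ on this factor is the additive character $\chi(1+F'(u)z)$. So only those $u$ with $|q(u)|\le1/(tr')=mr$ contribute. This forces $|q'(u)|=|c|=m$ and confines $u$ to at most two balls of radius $r$. That settles $\Lambda=p^{2j}$. If $\Lambda=p^{2j+1}$, the denominator above may be dropped on each ball. What remains is a nondegenerate quadratic Gauss sum modulo $\mathfrak p$, which gains the missing $p^{-1/2}$.

For $\nu\in S_0$, constants may depend on $\nu$. The same argument, without the Gauss sum, handles large $\Lambda$, and the trivial bound handles bounded $\Lambda$.

Finally let $\nu\notin S_0$ and $c=0$. Then $|J_\nu|=|\int_{\mathfrak o_\nu^\times}\chi(a+bz)\,dz|$, with $\chi$ extended by zero off the units. The integral over $\mathfrak o_\nu$ vanishes if $tm>1$, and that over $\mathfrak p$ vanishes if $tm>p$. So $J_\nu\ll(1+tm)^{-1}$. The case $b=0$ is the same. This proves Proposition 2.6.

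*Second kind.* Left multiplication by $\gamma$ sends $(u,w,s,s')$ to $(\gamma u,\gamma w,s\beta(w),s'\beta(u))$. Also

$$\gamma w-\gamma u=\frac{(w-u)\det\gamma}{\beta(u)\beta(w)}$$

So on the support of the integrand, $|\det\gamma|\asymp1$, $|\log(\beta(w)/\beta(u))|\le1$ and $\delta\ll\rho$. The ratio $\alpha(w)/\alpha(u)$ is the product of $\gamma w/\gamma u$ and $\beta(w)/\beta(u)$. Its argument is at most $3<\pi$ in absolute value, so $|\alpha(u)+\alpha(w)|\gg1$.

In the variables $u/\rho$ and $\eta$ the amplitude is flat. The phase is given by $\tau(F(w)-F(u))$, and all its derivatives are $O(H\mu)$. We claim that its gradient is $\gg H\mu$.

If not, then for some small $\kappa$ we have $|F'(w)|\le\kappa\mu$ and $|F'(w)-F'(u)|\le\kappa\mu\delta/\rho$. Then $q(w)\ll\kappa\mu$ and $q(w)-q(u)\ll\kappa m\delta$. But

$$q(w)-q(u)=c\,(w-u)\big(\alpha(u)+\alpha(w)\big)$$

so $c\ll\kappa m$. Then also $b\beta(w)=q(w)-cw\alpha(w)\ll\kappa m$, contradicting the definition of $m$.

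The trivial bound for $R_\nu$ is $\delta^{d_\nu}$, and integration by parts now gives Proposition 2.8. ∎

## Appendix 2. A trilinear character sum

We prove Proposition 5.3. Three applications of Cauchy–Schwarz remove the coefficients. The homogeneity of $K$ then permits a Burgess shift in two variables, as in Pierce–Xu [PX]. The complete sums are treated by the method of moments of Xu [X], developed for trace functions in [FKMS]. We may assume that $Q$ is large, and hence that the residue characteristics are large.

*Local description of $K$.* By the Chinese remainder theorem, $K$ is a product of local sums.

Modulo a prime, $K(m,n)$ is the value at $n/m$ of the normalized multiplicative convolution of $\chi(1-x)$ and $\bar\chi(1-x)$. Up to sign, it is the trace function of a hypergeometric sheaf $\mathcal H$ with characters $(1,1;\chi,\bar\chi)$. By [K], Theorem 8.4.2, this sheaf is lisse of rank $2$ off $\{0,1,\infty\}$, geometrically irreducible, and pure, of weight $0$ in our normalization. Its local monodromy is a nontrivial unipotent at $0$ and a pseudoreflection at $1$. In particular its geometric monodromy group contains $SL_2$.

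Modulo $\mathfrak p^2$, stationary phase in the variable $\sigma=1+1/x$ gives

$$K(m,n)=\sum_{\sigma^2=1-m/n}\chi\Big(\frac{\sigma+1}{\sigma-1}\Big)\qquad d\log\frac{\sigma+1}{\sigma-1}=-\frac1\sigma\Big(\frac{dm}m-\frac{dn}n\Big)\tag{A2.1}$$

In every case $K\ll1$.

Let $P_\omega\in\mathfrak o^2$, for $\omega\in\{0,1\}^3$, be eight points that are distinct modulo each prime factor of $\mathfrak q_0$. Put

$$F(z)=\prod_\omega K(z+P_\omega)\qquad\Sigma(\mathbf b)=\sum_{z\in(\mathfrak o/\mathfrak q_0)^2}\ \prod_{i=1}^8F(z+b_i)\overline{F(z+b_{i+8})}$$

where the factors of $F$ with $\omega_1+\omega_2+\omega_3$ odd are conjugated.

**Lemma A2.2.** *Let $\mathfrak q_0=\mathfrak p$ or $\mathfrak p^2$. There is a subvariety of affine $32$–space over $\mathfrak o/\mathfrak p$, of bounded degree and dimension at most $28$, such that $\Sigma(\mathbf b)\ll Q$ whenever $\mathbf b\bmod\mathfrak p$ lies outside it.*

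**Proof:** Let $\mathbb F$ be any finite extension of $\mathfrak o/\mathfrak p$, and let $p$ denote its cardinality. Given points $z_j\in\mathbb F^2$, join $j$ to $j'\neq j$ when the sets $\{z_j+P_\omega\}$ and $\{z_{j'}+P_\omega\}$ meet. The points in each connected component of this graph can be chosen in $O(p^2)$ ways.

*The case $\mathfrak q_0=\mathfrak p$.* Exchanging summations,

$$\sum_{\mathbf b\in\mathbb F^{32}}|\Sigma(\mathbf b)|^8=\sum_{z_1,\dots,z_8}\Big|\sum_{b\in\mathbb F^2}\prod_{j=1}^4F(z_j+b)\overline{F(z_{j+4}+b)}\Big|^{16}$$

Only $O(p^8)$ tuples have no isolated vertex. For any other tuple, some point occurs exactly once among the $z_j+P_\omega$.

Write $b=(x,y)$ and fix $x$. As a function of $y$, the factor belonging to a point $(m,n)$ comes from an affine pullback of $\mathcal H$. Its finite points of non-scalar monodromy are $-n$ and $x+m-n$. For all but $O(1)$ values of $x$, distinct points give distinct such pairs. The corresponding sheaves are then non-isomorphic, even up to duality and rank one twists.

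By the Goursat–Kolchin–Ribet criterion ([K], Proposition 1.8.2), their joint monodromy group contains a product of copies of $SL_2$, one for each distinct point. One copy acts on the tensor product through a multiple of its standard representation, so there are no coinvariants. Deligne's theorem bounds the sum over $y$ by $O(p^{1/2})$. The sum over $b$ is therefore $O(p^{3/2})$, and

$$\sum_{\mathbf b}|\Sigma(\mathbf b)|^8\ll p^8\cdot p^{32}+p^{16}\cdot p^{24}\ll p^{40}$$

We conclude by Xu's argument ([X]; [FKMS], §2). The sum $\Sigma$ is the trace function of a complex of bounded complexity, mixed of integral weights. By [SFFK], affine space is a union of boundedly many smooth irreducible strata of bounded degree, on which its cohomology sheaves are lisse of bounded rank.

On each stratum, cancel equal constituents occurring with opposite signs. If only weights at most $2$ remain, then $\Sigma\ll p$ there. Otherwise Deligne's quasi-orthogonality and Hölder's inequality give $\sum|\Sigma|^8\gg p^{e+12}$ for infinitely many $\mathbb F$, where $e$ is the dimension of the stratum. Hence $e\le28$.

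*The case $\mathfrak q_0=\mathfrak p^2$.* Insert (A2.1) and sum over the lifts of each point modulo $\mathfrak p$. This gives $|\Sigma(\mathbf b)|\le Q\,\mathcal N(\mathbf b)$, where $\mathcal N(\mathbf b)$ counts the solutions $(z,(\sigma_{i\omega}))$ over the residue field of

$$\sigma_{i\omega}^2=1-\frac{m_{i\omega}}{n_{i\omega}}\qquad\sum_{i,\omega}\frac1{\sigma_{i\omega}}\Big(\frac1{m_{i\omega}},-\frac1{n_{i\omega}}\Big)=0$$

Here $(m_{i\omega},n_{i\omega})=z+b_i+P_\omega$, and $mn(m-n)\neq0$ throughout. Complex conjugations are absorbed by $\sigma\mapsto-\sigma$.

Detect the last equation by additive characters. For $\xi=(\xi',\xi'')\in\mathbb F^2$ put

$$K^\flat((m,n),\xi)=\sum_{\sigma^2=1-m/n}\psi_{\mathbb F}\Big(\frac{\xi'/m-\xi''/n}\sigma\Big)$$

Then

$$\sum_{\mathbf b}\mathcal N(\mathbf b)^4=p^{-8}\sum_{z_1,\dots,z_4}\ \sum_{\xi_1,\dots,\xi_4}\Big(\sum_{b\in\mathbb F^2}\prod_{j,\omega}K^\flat(b+z_j+P_\omega,\xi_j)\Big)^{16}$$

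The inner sum is an additive character sum on a multiquadratic cover of an open subset of the $b$–plane. By Deligne's theorem and uniform bounds for Betti numbers, it is $O(p^{3/2})$ unless the phase is constant on some geometric component. Here we use that the degrees are bounded and the characteristic is large.

For distinct points $P$, the functions $1-m/n$ with $(m,n)=b+P$ lie in distinct nontrivial square classes of $\overline{\mathbb F}(b)$. Their square roots are thus linearly independent, together with $1$. So a constant phase forces, for each $P$, a relation

$$\sum_{z_j+P_\omega=P}\pm\,\xi_j=0$$

in which each $j$ occurs at most once. Every component of the graph therefore imposes a nontrivial vector relation on its $\xi_j$. A component with $e$ vertices accounts for $O(p^2\cdot p^{2e-2})$ choices, so there are $O(p^8)$ such tuples in all. Hence

$$\sum_{\mathbf b}\mathcal N(\mathbf b)^4\ll p^{-8}\big(p^8\cdot p^{32}+p^{16}\cdot p^{24}\big)\ll p^{32}$$

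By Lang–Weil, the fourfold fibre power of the variety of solutions over $\mathbf b$–space has dimension at most $32$. The set of $\mathbf b$ with a fibre of positive dimension thus has dimension at most $28$. Its closure has bounded degree, since the equations form a single family over $\mathbb Z[\frac12]$ with parameters $P_\omega$. For all other $\mathbf b$ we have $\mathcal N(\mathbf b)\ll1$. ∎

**Proof of Proposition 5.3:** Let $\mathcal B=\mathcal B(Q^{1/4})\setminus\{0\}$, so that $|\mathcal B|\asymp Q^{1/4}$. Its elements are distinct and nonzero modulo each prime factor of $\mathfrak q_0$. Write $\mathbb E$ for an average, and $\mathcal T$ for the sum to be estimated. Extend $\alpha_1,\alpha_2$ by zero outside $\mathcal B(M)$.

The $i$th coefficient is invariant under translation along $e_i$, where $e_1=(0,1)$, $e_2=(1,0)$ and $e_3=(1,1)$. Substitute

$$(m,n)=z+a\,(b+h_1e_1+h_2e_2+h_3e_3)$$

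and average over $a\in\mathcal B$, $b\in\mathcal B^2$ and $h\in\mathcal B^3$. Then $z$ ranges over $\mathcal B(O(M))^2$.

Apply Cauchy–Schwarz three times in $h$, which is Gowers's box inequality, and then Hölder in $a,b,z$. Since $K$ is homogeneous of degree zero, we obtain

$$|\mathcal T/M^2|^8\ll\mathbb E_{h^0,h^1}\,\mathbb E_{a,z}\,|G(\bar az)|\qquad G(y)=\mathbb E_{b\in\mathcal B^2}F(y+b)\tag{A2.3}$$

Here $\bar a$ is the inverse of $a$ modulo $\mathfrak q_0$, and $F$ is formed with $P_\omega=\sum_ih_i^{\omega_i}e_i$. These eight points are distinct modulo each prime factor, except for a proportion $O(Q^{-1/4})$ of the pairs $h^0,h^1$. Assume that they are distinct.

A variety of bounded degree and dimension at most $28$ contains $O(|\mathcal B|^{28})$ points of $\mathcal B^{32}$. So Lemma A2.2, the Chinese remainder theorem and the trivial bound $\Sigma\ll Q^2$ give

$$\sum_{y\in(\mathfrak o/\mathfrak q_0)^2}|G(y)|^{16}=\mathbb E_{\mathbf b}\,\Sigma(\mathbf b)\ll Q+Q^2|\mathcal B|^{-4}\ll Q$$

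Let $r(y)$ count the pairs $(a,z)$ with $\bar az\equiv y$. Since $Q^{1/4}M=o(Q)$, the congruence $a'z\equiv az'$ is an equality. The divisor bound then gives $\sum r(y)^2\ll Q^{1/4+\varepsilon}M^2$, while $\sum r(y)\asymp Q^{1/4}M^2$. By Hölder's inequality,

$$\mathbb E_{a,z}|G(\bar az)|\le\Big(\sum r\Big)^{-1/8}\Big(\sum r^2\cdot\sum|G|^{16}\Big)^{1/16}\ll Q^\varepsilon\Big(\frac Q{Q^{1/4}M^2}\Big)^{1/16}\le Q^{-1/64+\varepsilon}$$

Inserting this in (A2.3) gives $\mathcal T\ll M^2Q^{-1/512+\varepsilon}$. ∎
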